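\documentclass{amsart}
\usepackage{mathptmx, amssymb, enumerate, colonequals}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\def\ffrac{\operatorname{frac}}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}
\def\perf{{\operatorname{perf}}}
\def\perfd{{\operatorname{perfd}}}

\def\frakm{\mathfrak{m}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}

\def\calC{\mathcal{C}}
\def\calE{\mathcal{E}}
\def\calG{\mathcal{G}}
\def\calH{\mathcal{H}}
\def\calL{\mathcal{L}}
\def\calM{\mathcal{M}}
\def\calO{\mathcal{O}}
\def\calP{\mathcal{P}}
\def\calV{\mathcal{V}}
\def\calW{\mathcal{W}}
\def\calY{\mathcal{Y}}

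\def\FFp{\mathbb{F}_{\!p}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}

\def\phi{\varphi}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\to{\longrightarrow}
\def\mapsto{\longmapsto}

\begin{document}
\title{Abelian extensions of complete regular rings have small Cohen-Macaulay algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Roberts proved that the integral closure $S$ of a regular local ring $R$ in an abelian extension of its fraction field is Cohen-Macaulay when the degree is a unit in~$R$. For other degrees this fails, both in positive and in mixed characteristic. We prove that, whatever the degree, $S$ has a module-finite extension that is a complete intersection, as long as $R$ contains a field or is Henselian. In particular, $S$ has a small Cohen-Macaulay algebra, and Hochster's small Cohen-Macaulay conjecture holds for all abelian extensions of all complete regular local rings, including the ramified ones.
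\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our point of departure is a theorem of Roberts \cite{Roberts}:

\begin{theorem}[Roberts]
Let $S$ be the integral closure of a regular local ring $R$ in a finite abelian extension of $\ffrac(R)$. If the degree of the extension is a unit in $R$, then $S$ is Cohen-Macaulay.
\end{theorem}

The hypothesis on the degree is needed. This was shown by Koh \cite[Example~2.4]{Koh} in mixed characteristic, and by Maithani, Singh, and Sridhar \cite{MSS} in each positive characteristic. In these examples the ring $S$ nonetheless has a \emph{small Cohen-Macaulay algebra}, i.e., a module-finite extension ring that is Cohen-Macaulay; see \cite{Katz:Sridhar, MSS}. That is a real restriction on a ring: Bhatt \cite{Bhatt:small} constructed complete normal local domains of positive characteristic with no such algebra, and examples in mixed characteristic are given in \cite{ST}. Even Hochster's conjecture \cite{Hochster} that a complete local domain has a finitely generated maximal Cohen-Macaulay \emph{module} has recently announced counterexamples in characteristic zero \cite{Chen, OpenAI}; see \cite{Anghel} for the graded version.

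Whether abelian and radical extensions of regular local rings have small Cohen-Macaulay modules or algebras has been studied mainly for $R$ unramified of mixed characteristic $p$. Katz \cite{Katz} constructed a maximal Cohen-Macaulay module of rank one when a single $p$-th root is adjoined, and Sridhar \cite{Sridhar1, Sridhar2} did so for certain extensions generated by two $p$-th roots. The closest result to ours is due to Katz and Sridhar \cite{Katz:Sridhar}: the ring $S$ has a small Cohen-Macaulay algebra if $R$ is unramified, the Galois group is abelian with $p$-torsion killed by $p$, and the extension is ``of tamely $p$-ramified type,'' a condition on the ramification in codimension one over $p$. We prove the following, with no condition on the abelian group, on the ramification of the extension, or on the ramification of $R$:

\begin{theorem}
\label{theorem:main}
Let $R$ be a regular local ring that contains a field or is Henselian. Let $S$ be the integral closure of $R$ in a finite abelian extension $L$ of $\ffrac(R)$. Then $S$ has a module-finite extension ring that is free over $R$ and is a complete intersection.

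In particular, $S$ has a small Cohen-Macaulay algebra, and hence a finitely generated maximal Cohen-Macaulay module.
\end{theorem}

The algebra that we construct is not claimed to be a domain, and in mixed characteristic we have no bound on its rank. We also note that the earlier results quoted above do not require $R$ to be Henselian.

To explain the idea, suppose that the Galois group is killed by a power $q$ of the residue characteristic $p$. A geometric fiber of $\Spec S\to\Spec R$ is an orbit of an abelian group, so a formal sum of its points, with coefficients in $\ZZ/q\ZZ$ adding up to $1$, has a barycenter. Thus, in place of a family of points, which is a ring homomorphism out of $S$, it suffices to produce a family of zero-cycles of degree one. Such a family is a \emph{linear} map on Witt vectors that commutes with Frobenius; this is the subject of \S\ref{section:barycenter}. Using the flatness of Frobenius, we obtain such a map by solving a system with as many equations as unknowns. This settles positive characteristic in~\S\ref{section:positive}. In mixed characteristic, the same method gives homomorphisms modulo each power of $p$ in \S\ref{section:approximate}. In \S\ref{section:exact} we apply it to a deformation of the abelian cover, and obtain an actual homomorphism by cutting down the resulting complete intersection.

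%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite complete intersections}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \emph{finite complete intersection} over a ring $R$ is a nonzero $R$-algebra $B$ that is free of finite rank, and whose fibers are complete intersections. This notion is stable under base change, composition, and tensor products. If $R$ is regular local, it suffices to check the closed fiber, or equivalently, that the local rings of $B$ are complete intersections; if $B$ is local as well, then it has a presentation $R[z_1,\dots,z_r]/(h_1,\dots,h_r)$.

To prove Theorem~\ref{theorem:main}, it suffices to find an $R$-algebra homomorphism from $S$ to a finite complete intersection: its kernel contracts to zero in $R$, and is therefore zero.

\begin{lemma}
\label{lemma:factor}
Let $(R,\frakm)$ be a complete regular local ring, and $C\colonequals R[z_1,\dots,z_r]/(h_1,\dots,h_r)$. If $C/\frakm C$ is nonzero and Artinian, then $C$ maps to a finite complete intersection over $R$.
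\end{lemma}

\begin{proof}
Since $R$ is Henselian, $C$ has a direct factor $B$ that is module-finite over $R$, with $B/\frakm B=C/\frakm C$, see \cite[Tag~04GG]{Stacks}. At each maximal ideal of $B$, the $h_j$ and a system of parameters for $R$ together form a system of parameters for the corresponding localization of $R[z]$. Thus $B$ is a complete intersection, and is free over $R$.
\end{proof}

The next lemma is the Kummer theory argument by which Roberts's theorem is proved in \cite[\S3]{Katz:Sridhar}.

\begin{lemma}
\label{lemma:tame}
Let $R$ be a regular semilocal domain containing $1/\nu$ and a primitive $\nu$-th root of unity. Let $S$ be its integral closure in a finite abelian extension $L$ of exponent dividing~$\nu$. Then there exist $f_1,\dots,f_r\in R$, the nonunits among which are pairwise nonassociate primes, and an $R$-algebra homomorphism
\[
S\to R[z_1,\dots,z_r]/(z_1^\nu-f_1,\ \dots,\ z_r^\nu-f_r).
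\]
Consequently, Theorem~\ref{theorem:main} holds when the degree of the extension is a unit in $R$.
\end{lemma}

\begin{proof}
The ring $R$ is a UFD, so Kummer theory provides elements $f_j$ of this kind whose $\nu$-th roots generate a field containing $L$. The displayed algebra is Cohen-Macaulay and regular in codimension one. It is thus a product of normal domains, each of which receives~$S$. For the last statement, first adjoin a primitive $\nu$-th root of unity, with $\nu$ the degree; this is a finite \'etale extension.
\end{proof}

We will often use the following fact, see \cite[Chapter~V, \S2]{Bourbaki}: if a finite group $\Gamma$ acts on a ring $T$, then each homomorphism from $T^\Gamma$ to an algebraically closed field extends to $T$, and the extensions form a single $\Gamma$-orbit. We call a module-finite map $C\to C'$ a \emph{universal homeomorphism} if each homomorphism from $C$ to an algebraically closed field has exactly one extension to $C'$.

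Fix a prime $p$. In the setting of Theorem~\ref{theorem:main}, write the Galois group as $G=G_1\times G_2$, where $G_1$ is the Sylow $p$-subgroup. Set $S_1\colonequals S^{G_2}$ and $S_2\colonequals S^{G_1}$, so that the field $L_i\colonequals\ffrac(S_i)$ has Galois group $G_i$ over $\ffrac(R)$.

\begin{lemma}
\label{lemma:primary}
The map $S_1\otimes_RS_2\to S$ is a universal homeomorphism.
\end{lemma}

\begin{proof}
The extensions to $S$ of a homomorphism from $R$ to an algebraically closed field form an orbit $G/I$. As the orders of $G_1$ and $G_2$ are coprime, $I=I_1\times I_2$ with $I_i\subseteq G_i$. The extensions to $S_i$ then form the set $G_i/I_i$, and $G/I=G_1/I_1\times G_2/I_2$.
\end{proof}

The following is from \cite{Popescu:Neron, Popescu:Swan}:

\begin{theorem}[Popescu]
\label{theorem:popescu}
Each regular local ring $R$ is a filtered colimit, along local homomorphisms, of regular local rings that are essentially of finite type over $\ZZ$. If $R$ contains $\FFp$, these rings may be chosen to contain $\FFp$.
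\end{theorem}

\begin{lemma}
\label{lemma:reduction}
It suffices to prove Theorem~\ref{theorem:main} in the following two cases:
\begin{enumerate}[\quad\rm(a)]
\item $R$ is essentially of finite type over $\FFp$;
\item $R$ is complete of mixed characteristic $p$, and its residue field $k$ has $[k:k^p]<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Residue characteristic zero is covered by Lemma~\ref{lemma:tame}. Otherwise, choose a nonzero element $a\in R$ such that $S[1/a]$ is a $G$-torsor over $R[1/a]$. These data are finitely presented, so they descend to one of the rings $R_0$ in Theorem~\ref{theorem:popescu}: we have $S=S_0\otimes_{R_0}R$, where $S_0$ is a module-finite $R_0$-algebra that is generically a $G$-torsor. Then $S_0$ maps to the integral closure of $R_0$ in an abelian field extension, and likewise with the completion $\widehat{R_0}$ in place of~$R_0$. In characteristic $p$, apply case~(a) to $R_0$, and change base to $R$.

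In mixed characteristic, case~(b) shows that $S_0$ maps to a finite complete intersection over $\widehat{R_0}$. An algebra structure on a free module of given rank, along with a homomorphism from $S_0$, is a solution of a finite system of polynomial equations over $R_0$. By Artin approximation \cite[Theorem~1.10]{Artin}, there is a solution over the Henselization $R_0^h$ with the same closed fiber. Since $R$ is Henselian, we may change base along $R_0^h\to R$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Barycenters of zero-cycles}
\label{section:barycenter}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use perfectoid rings in the sense of \cite{BS}; those of characteristic $p$ are the perfect rings. We write $W$ and $W_n$ for the $p$-typical Witt vectors and their truncations, $\phi$ for Frobenius, and $P^\flat$ for the tilt of $P$. A \emph{test ring} is a $p$-adically complete valuation ring of rank at most one, possibly of characteristic $p$, whose fraction field is algebraically closed. Test rings are perfectoid.

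\begin{theorem}[Bhatt-Scholze]
\label{theorem:bs}
Let $P=W(P^\flat)/(d)$ be a perfectoid ring.
\begin{enumerate}[\quad\rm(1)]
\item Tilting is an equivalence from perfectoid $P$-algebras to $d$-adically complete perfect $P^\flat$-algebras, with inverse $W(-)/(d)$. In particular, products of perfectoid $P$-algebras are perfectoid, and pushouts correspond to $d$-adically completed tensor products.
\item Each module-finite $P$-algebra $C$ has a universal map $C\to C_\perfd$ to a perfectoid ring.
\item There is an embedding of $P$ in a product $P'$ of test rings with the following property: an element $a\in P'$ lies in $P$ whenever $u(a)=v(a)$ for all pairs of homomorphisms $u,v$ from $P'$ to a test ring that agree on $P$.
\end{enumerate}
\end{theorem}

For (1) and (2), see \cite[Theorems~3.10 and~10.11]{BS} and \cite[\S2.1]{CS}. Part (3) is arc descent. Indeed, $P$ has a $p$-complete arc cover by a product $P'$ of test rings, \cite[Remark~8.9]{BS} or \cite[\S2.2]{CS}, and by \cite[Proposition~8.10]{BS} it is the equalizer of the two maps from $P'$ to the perfectoid ring $P'\widehat\otimes_PP'$. The latter ring embeds in a product of test rings for the same reason.

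\begin{lemma}
\label{lemma:homeo}
If $C\to C'$ is a universal homeomorphism, then each homomorphism from $C$ to a perfectoid ring $P$ extends to $C'$.
\end{lemma}

\begin{proof}
Test rings are integrally closed, so each homomorphism from $C$ to a test ring extends uniquely to $C'$. This gives a map $C'\to P'$, whose image lies in $P$ by Theorem~\ref{theorem:bs}\,(3).
\end{proof}

We next isolate the property of abelian extensions that we need, in a form that survives the deformation of \S\ref{section:exact}.

\begin{definition}
\label{definition:type}
Let $R$ be a Noetherian normal domain. A module-finite $R$-algebra $C$ is of \emph{$p$-abelian type} if there is a finite Galois extension of $\ffrac(R)$, with group $\Gamma$, and with $T$ the integral closure of $R$, for which the following holds. The set $\Omega$ of $R$-algebra homomorphisms $C\to T$ is nonempty, and carries a transitive action $(h,\omega)\mapsto h+\omega$ of a finite abelian $p$-group $H$, such that:
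\begin{enumerate}[\quad\rm(i)]
\item $\Gamma$ acts on $H$ by automorphisms, and $\gamma\circ(h+\omega)=\gamma(h)+\gamma\circ\omega$;
\item if $\omega\equiv\omega'$ modulo a prime ideal $\frakq$ of $T$, then $h+\omega\equiv h+\omega'$ modulo $\frakq$ for all $h\in H$.
\end{enumerate}
\end{definition}

The ring $S_1$ is of $p$-abelian type: take $T=S_1$, with $H=G_1$ acting on $\Omega$ by precomposition, and with $\Gamma$ acting trivially on $H$.

\begin{proposition}
\label{proposition:barycenter}
Let $C$, $T$, and $H$ be as in Definition~\ref{definition:type}, and suppose $q=p^n$ kills $H$, where $n\ge1$. Let $P$ be a perfectoid $R$-algebra, $Q$ a perfectoid $P$-algebra, and set $T_P\colonequals(T\otimes_RP)_\perfd$. Suppose there is a $W_n(P^\flat)$-linear map
\[
\lambda\colon W_n(T_P^\flat)\to W_n(Q^\flat)\qquad\text{with}\quad\lambda(1)=1\quad\text{and}\quad\lambda\circ\phi=\phi\circ\lambda.
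\]
Then there is an $R$-algebra homomorphism $C\to Q$.
\end{proposition}

\begin{proof}
For a perfectoid $Q$-algebra $V$, let $\lambda_V\colon W_n(T_P^\flat)\to W_n(V^\flat)$ be the map induced by $\lambda$, and let $X(V)$ be the set of $R$-algebra homomorphisms $T\to V$. Each $x\in X(V)$ extends uniquely to a $P$-algebra map $T_P\to V$, which induces $\tilde x\colon W_n(T_P^\flat)\to W_n(V^\flat)$. If $V$ is a test ring, then $X(V)$ is a single $\Gamma$-orbit.

\emph{Step 1: the cycle at a test ring.} Let $V$ be a test ring over $Q$, and set $X\colonequals X(V)$. We claim that there are unique elements $m_x\in\ZZ/q\ZZ$ with
\begin{equation}
\label{equation:cycle}
\lambda_V\ =\ \sum_{x\in X}m_x\,\tilde x.
\end{equation}

Set $T_V\colonequals(T\otimes_RV)_\perfd$, and consider the map $T_V\to V^X$. It is injective. Indeed, $T_V$ embeds in a product of test rings $V'$, and since $X(V)\to X(V')$ is surjective, each map $T_V\to V'$ factors through one of the projections $T_V\to V$. By the Chinese remainder theorem, $T_V$ contains $cV^X$ for some nonzero $c\in V$. Setting $\kappa\colonequals\ffrac(V^\flat)$, we deduce that
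\[
T_V^\flat\otimes_{V^\flat}\kappa\ =\ \kappa^X.
\]
This is immediate if $V$ has characteristic $p$. Otherwise, the $p$-torsion-free perfectoid ring $T_V$ is closed under $p$-th roots in $T_V[1/p]$, see \cite[\S2.1.7]{CS}, and so contains all tuples with entries in the maximal ideal of $V$. Since the tilt is the inverse limit along the $p$-th power map, $T_V^\flat$ is a subring of $(V^\flat)^X$ that contains all tuples with entries in the maximal ideal of~$V^\flat$, and the equality follows.

By the universal property, $T_V$ is the pushout of $T_P$ and $V$ over $P$ among perfectoid rings, so $T_V^\flat$ is the $d$-adic completion of $T_P^\flat\otimes_{P^\flat}V^\flat$. On perfect rings, $W_n$ commutes with tensor products and with $d$-adic completion. Hence each $W_n(P^\flat)$-linear map $W_n(T_P^\flat)\to W_n(V^\flat)$ extends uniquely to a $W_n(V^\flat)$-linear map $W_n(T_V^\flat)\to W_n(V^\flat)$, and then localizes to a linear form on $W_n(\kappa)^X$. The maps $\tilde x$ give the coordinate projections. By uniqueness, the form given by $\lambda_V$ commutes with $\phi$, so its coefficients lie in the ring of $\phi$-invariants of $W_n(\kappa)$, which is $\ZZ/q\ZZ$. This proves the claim. Evaluating~\eqref{equation:cycle} at $1$ gives $\sum m_x=1$.

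\emph{Step 2: its barycenter.} Dividing $H$ by the kernel of its action, we may assume that it acts simply transitively on $\Omega$. Fix $\omega_0\in\Omega$, and define $h_\gamma\in H$ by $\gamma\circ\omega_0=h_\gamma+\omega_0$. For an element $\mu=\sum\mu_\gamma\gamma$ of the group ring $(\ZZ/q\ZZ)[\Gamma]$ with $\sum\mu_\gamma=1$, set
\[
\beta(\mu)\ \colonequals\ \Big(\sum\mu_\gamma h_\gamma\Big)+\omega_0\ \in\ \Omega.
\]
Condition (i) gives $h_{\gamma\gamma'}=\gamma(h_{\gamma'})+h_\gamma$, and therefore
\begin{equation}
\label{equation:equivariant}
\beta(\gamma\mu)\ =\ \gamma\circ\beta(\mu).
\end{equation}
For a test ring $V$ over $Q$, Step~1 allows us to choose $x\in X(V)$ and $\mu$ such that
\begin{equation}
\label{equation:mu}
\lambda_V\ =\ \sum_{\gamma\in\Gamma}\mu_\gamma\,\widetilde{x\circ\gamma}.
\end{equation}
We claim that the homomorphism $b_V\colonequals x\circ\beta(\mu)\colon C\to V$ does not depend on the choices.

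First fix $x$, and let $\frakq$ be its kernel. By (ii), the congruence classes modulo $\frakq$ in $\Omega$ are the orbits of a subgroup $H_\frakq$ of $H$. If $x\circ\gamma=x\circ\gamma'$, then $h_\gamma-h_{\gamma'}\in H_\frakq$. By the uniqueness in Step~1, the sum of the $\mu_\gamma$ over each fiber of $\gamma\mapsto x\circ\gamma$ is determined by $\lambda_V$. Thus $\sum\mu_\gamma h_\gamma$ is determined modulo $H_\frakq$, and so $x\circ\beta(\mu)$ is independent of $\mu$. Next, if the pair $(x\circ\gamma,\mu)$ satisfies~\eqref{equation:mu}, then so does $(x,\gamma\mu)$, and the two pairs give the same homomorphism by~\eqref{equation:equivariant}. This proves the claim.

\emph{Step 3: descent.} Embed $Q$ in $Q'=\prod V_i$ as in Theorem~\ref{theorem:bs}\,(3), and let $b\colon C\to Q'$ have components $b_{V_i}$. For each $i$, choose a pair $(x_i,\mu_i)$ as in~\eqref{equation:mu}. The group ring is finite, so grouping the factors by the value of $\mu_i$ writes $Q'$ as a finite product of perfectoid rings $Q'_\mu$. The $x_i$ assemble to elements $x_\mu\in X(Q'_\mu)$. The equation~\eqref{equation:mu} holds over $Q'_\mu$ for the pair $(x_\mu,\mu)$, since it holds in each factor, and the component of $b$ in $Q'_\mu$ is $x_\mu\circ\beta(\mu)$.

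A homomorphism $u$ from $Q'$ to a test ring $V$ factors through some $Q'_\mu$. The pair $(u\circ x_\mu,\mu)$ then satisfies~\eqref{equation:mu} over $V$, so $u\circ b=b_V$. By Step~2, this depends only on the restriction of $u$ to $Q$. Hence the image of $b$ lies in $Q$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Positive characteristic}
\label{section:positive}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a domain $R$, let $R^+$ denote its integral closure in an algebraic closure of $\ffrac(R)$. We need the following consequence of the main theorem of \cite{HH}:

\begin{theorem}[Hochster-Huneke]
\label{theorem:hh}
If $R$ is an excellent regular local ring of positive characteristic, then $R^+$ is faithfully flat over $R$.
\end{theorem}

The next lemma supplies the equations for our complete intersections. They resemble those in the ``equational lemma'' of \cite{HH}.

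\begin{lemma}
\label{lemma:equations}
Let $A$ be a Noetherian ring with an endomorphism $\phi$ that is finite and free. Let $M$ be an $A$-algebra with a compatible endomorphism $\phi$, such that $A\to M$ splits as a map of $A$-modules. Let $\Sigma\subseteq M$ be a finite set containing $1$.

Then there are $A$-linear maps $\lambda_0,\dots,\lambda_r\colon M\to A$ and elements $c_{jk}\in A$ with the following property. For each $A$-algebra $A'$ with a compatible endomorphism $\phi$, and all $z_1,\dots,z_r\in A'$, the map $\lambda\colonequals\lambda_0+\sum_{j=1}^r z_j\lambda_j\colon M\to A'$ satisfies $\lambda(1)=1$, and
\[
\phi(\lambda(a))-\lambda(\phi(a))\ =\ \sum_{k=1}^r\Big(\phi(z_k)-c_{0k}-\sum_{j=1}^rc_{jk}z_j\Big)\,\phi(\lambda_k(a))\qquad\text{for }a\in\Sigma.
\]
\end{lemma}

\begin{proof}
The restrictions to $\Sigma$ of the $A$-linear maps $M\to A$ form a submodule of $A^\Sigma$, which is finitely generated. Choose $\lambda_0,\dots,\lambda_r$ whose restrictions generate it. Using the splitting, we may arrange that $\lambda_0(1)=1$, and that $\lambda_j(1)=0$ for $j\ge1$.

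Let $\{e_i\}$ be a basis for $A$ over itself via $\phi$. For each $j$, the equation
\[
\lambda_j(\phi(a))\ =\ \sum_ie_i\,\phi(\lambda_{ji}(a))\qquad\text{for }a\in M
\]
defines $A$-linear maps $\lambda_{ji}\colon M\to A$. On $\Sigma$, each of these is an $A$-linear combination of $\lambda_0,\dots,\lambda_r$. Hence there are $c_{jk}\in A$ with
\[
\lambda_j(\phi(a))\ =\ \sum_{k=0}^rc_{jk}\,\phi(\lambda_k(a))\qquad\text{for }a\in\Sigma\text{ and }0\le j\le r.
\]
Taking $a=1$ gives $c_{j0}=\lambda_j(1)$. The terms with $k=0$ therefore cancel in $\phi(\lambda(a))-\lambda(\phi(a))$, and the formula follows.
\end{proof}

We are thus led to the system of equations
\begin{equation}
\label{equation:system}
\phi(z_k)\ =\ c_{0k}+\sum_{j=1}^rc_{jk}z_j\qquad\text{for }1\le k\le r.
\end{equation}
Suppose the $c_{jk}$ lie in $W_\ell(B_0)$ for a nonzero $\FFp$-algebra $B_0$, and that $z_k=(z_{k,0},\dots,z_{k,\ell-1})$ are Witt vectors with indeterminate components. The $i$-th component of~\eqref{equation:system} expresses~$z_{k,i}^p$ as a linear form in $z_{1,i},\dots,z_{r,i}$ plus a polynomial in the components of index less than~$i$. These $r\ell$ equations in $r\ell$ unknowns therefore define a finite complete intersection over~$B_0$, with basis the monomials in which all exponents are less than $p$.

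\begin{proof}[Proof of Theorem~\ref{theorem:main} in case \textup{(a)} of Lemma~\ref{lemma:reduction}]
The ring $R$ is a localization of a smooth $\FFp$-algebra. Hence $R=A/pA$ for a $p$-adically complete regular local ring $A$ that is flat over~$\ZZ_p$, and Frobenius lifts to an endomorphism $\phi$ of $A$, which is finite and free. The lift determines a homomorphism $A\to W(A)\to W(R)$ that commutes with $\phi$.

Choose $q=p^n$ killing $G_1$, with $n\ge1$, and set $M\colonequals W_n(S_1)$. This is a finitely generated $A/qA$-module, as it has a finite filtration whose quotients are Frobenius pushforwards of $S_1$. Both $A/qA$ and $W_n(R^+)$ are flat over $\ZZ/q\ZZ$, and the map $A/qA\to W_n(R^+)$ reduces modulo $p$ to $R\to R^+$. By Theorem~\ref{theorem:hh} it is faithfully flat. It factors through $M$, so $A/qA\to M$ is pure, and hence split.

Apply Lemma~\ref{lemma:equations} to $A/qA\to M$, with $\Sigma$ a set of module generators containing $1$. Let $B_1$ be the finite complete intersection over $R$ defined by~\eqref{equation:system} in Witt vectors of length $n$. The resulting $A$-linear map $\lambda\colon W_n(S_1)\to W_n(B_1)$ commutes with $\phi$ on $\Sigma$, and hence everywhere. The colimit of $A/qA$ along $\phi$ is $W_n(R_\perf)$, where $R_\perf$ denotes the perfection. Passing to colimits thus gives a $W_n(R_\perf)$-linear map
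\[
W_n\big((S_1)_\perf\big)\to W_n\big((B_1)_\perf\big)
\]
that preserves $1$ and commutes with $\phi$. Proposition~\ref{proposition:barycenter}, with $P=R_\perf$, now yields an $R$-algebra homomorphism $S_1\to(B_1)_\perf$.

By Lemma~\ref{lemma:tame}, the ring $S_2$ maps to a finite complete intersection $B_2$. Set $B\colonequals B_1\otimes_RB_2$. Lemmas~\ref{lemma:primary} and~\ref{lemma:homeo} give an $R$-algebra homomorphism $S\to B_\perf$. Since $S$ is finitely presented, it maps to the Frobenius pushforward $\phi^e_*B$ for some $e$. This is a finite complete intersection over $R$, as its structure map is the composite of $\phi^e\colon R\to R$ and $R\to B$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Approximation in mixed characteristic}
\label{section:approximate}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

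For the rest of the proof, $(R,\frakm,k)$ is as in case~(b) of Lemma~\ref{lemma:reduction}. The role of Theorem~\ref{theorem:hh} is played by \cite[Corollary~5.17]{Bhatt:plus}:

\begin{theorem}[Bhatt]
\label{theorem:bhatt}
Let $R$ be a complete local domain of mixed characteristic $p$. Then each system of parameters for $R$ is a regular sequence on the $p$-adic completion $\widehat{R^+}$.
\end{theorem}

By Cohen's structure theorem, $R=A/(d)$, where $A$ is a power series ring in variables $x_1,\dots,x_{\dim R}$ over a Cohen ring for $k$, and $d=p-f$ with $f\in(x)A$. Lift Frobenius to the Cohen ring, and extend it to $A$ by $\phi(x_i)=x_i^p$. Since $[k:k^p]$ is finite, $\phi$ is finite and free. Let $A=A_0\to A_1\to\cdots$ be the direct system of copies of $A$ along $\phi$, and let $A_\infty$ be its colimit. The ring
\[
R_e\ \colonequals\ A_e/dA_e\ \cong\ A/(p-\phi^e(f))
\]
is a complete regular local ring, and is a finite complete intersection over $R$. We fix compatible embeddings of the $R_e$ in $R^+$.

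The lift $\phi$ makes $A$ a $\delta$-ring, and $\delta(d)$ is a unit. We use two facts about $\delta$-rings from \cite[\S2 and Theorem~3.10]{BS}.

First, $W$ is right adjoint to the forgetful functor from $\delta$-rings to rings. Thus, if an algebra over a $\delta$-ring is defined by generators and relations as a $\delta$-algebra, one obtains a presentation as an ordinary algebra by regarding each generator as a Witt vector with indeterminate components, and imposing all components of the relations.

Second, suppose that $D$ is a $\delta$-algebra over $A$ on which $\phi$ is bijective, with $(p,d)$-adic completion $\widehat D$. Then $Q\colonequals\widehat D/d\widehat D$ is perfectoid, $W(Q^\flat)=\widehat D$, and $Q/p^NQ=D/(d,p^N)D$ for each $N$.

\begin{proposition}
\label{proposition:approximate}
Let $C$ be an $R$-algebra of $p$-abelian type. For each $N\ge1$, there exist a finite complete intersection $B$ over $R$, and an $R$-algebra homomorphism $C\to B/p^NB$.
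\end{proposition}

\begin{proof}
Let $T$ be as in Definition~\ref{definition:type}. Let $P$ be the perfectoid ring $\widehat{A_\infty}/(d)$, and set $M\colonequals W(T_P^\flat)$, with $T_P$ as in Proposition~\ref{proposition:barycenter}.

We first check that $A_e\to M$ splits for each $e$. The ring $\widehat{R^+}$ is perfectoid, and receives $T$ and $P$, and hence $T_P$. So $M$ maps to $M'\colonequals W\big((\widehat{R^+})^\flat\big)$. The element $d$ is a nonzerodivisor on $M'$, with quotient $\widehat{R^+}$. By Theorem~\ref{theorem:bhatt} applied to $R_e$, a regular system of parameters for $A_e$ that begins with $d$ is a regular sequence on $M'$. It follows that $A_e\to M'$ induces a map on top local cohomology that is nonzero on the socle, and so is injective. Since $A_e$ is complete and regular, $A_e\to M'$ splits by Matlis duality, and hence so does $A_e\to M$.

Let $D$ be the $\delta$-algebra over $A_\infty$ with generators $\langle a\rangle$ for $a\in M$, and relations
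\begin{equation}
\label{equation:relations}
\langle1\rangle=1,\qquad\langle a+a'\rangle=\langle a\rangle+\langle a'\rangle,\qquad\langle ca\rangle=c\langle a\rangle,\qquad\phi(\langle a\rangle)=\langle\phi(a)\rangle,
\end{equation}
where $a,a'\in M$ and $c\in A_\infty$. The automorphism $\phi$ of the pair $(A_\infty,M)$ induces an automorphism of the $\delta$-ring $D$. This agrees with the Frobenius of $D$ on $A_\infty$ and on the generators, so the Frobenius of $D$ is bijective. Thus $Q\colonequals\widehat D/d\widehat D$ is a perfectoid $P$-algebra. The map $M\to\widehat D=W(Q^\flat)$ with $a\mapsto\langle a\rangle$ is linear over $A_\infty$, and hence over $\widehat{A_\infty}=W(P^\flat)$ by continuity. Its truncations satisfy the hypotheses of Proposition~\ref{proposition:barycenter}, so we obtain an $R$-algebra homomorphism
\[
C\to Q\to D/(d,p^N)D.
\]
Write $C=R[y]/(g_1,\dots,g_s)$. We have shown that the finite system of equations $g_j(y)=p^Ny_j'$ has a solution in $D/dD$. We need a solution in a finite complete intersection.

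As an algebra over $\varinjlim R_e$, the ring $D/dD$ is generated by the components of Witt vectors $\langle a\rangle$, subject to the components of~\eqref{equation:relations}. Our solution involves only finitely many coefficients and finitely many of these relations. Hence there are integers $e$ and $\ell$, and a finite set $\Sigma\subseteq M$ containing $1$, such that the system has a solution in every $R_e$-algebra $B$ for which there is an $A_e$-linear map $\lambda\colon M\to W(B)$ with
\[
\lambda(1)=1,\qquad\text{and}\qquad\phi(\lambda(a))=\lambda(\phi(a))\ \text{ in }W_\ell(B)\ \text{ for }a\in\Sigma.
\]

Apply Lemma~\ref{lemma:equations} to $A_e\to M$ and $\Sigma$. Take Witt vectors
\[
z_k\ \colonequals\ (z_{k,0},\ \dots,\ z_{k,\ell-1},\ 0,\ 0,\ \dots)\qquad\text{for }1\le k\le r,
\]
and let $B'$ be the quotient of $R_e[z_{k,i}]$ by the first $\ell$ components of the equations~\eqref{equation:system}. By that lemma, each $B'$-algebra carries a map $\lambda$ as required. The ring $B'$ is defined by $r\ell$ equations in $r\ell$ unknowns. Its closed fiber is given by the system~\eqref{equation:system} over a field of characteristic $p$, and so is nonzero and Artinian. By Lemma~\ref{lemma:factor}, it maps to a finite complete intersection over $R_e$, and this is also one over $R$.
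\end{proof}

The same truncation argument gives a substitute for the Frobenius pushforward used at the end of \S\ref{section:positive}. The ring $D_0$ below is an uncompleted prismatic envelope, as in the proof of Andr\'e's flatness lemma in \cite[\S7]{BS}.

\begin{proposition}
\label{proposition:frobenius}
Let $C$ be a finite complete intersection over $R$, and let $C\subseteq C'\subseteq C[1/p]$ be such that $C\to C'$ is a universal homeomorphism. Then $C'$ maps to a finite complete intersection over $R$.
\end{proposition}

\begin{proof}
Passing to a direct factor, assume that $C$ is local. Then $C=A[z]/(d,h_1,\dots,h_r)$, where $z=z_1,\dots,z_r$. Choose $N$, and finitely many $a_i\in A[z]$, such that the elements $a_i/p^N$ generate $C'$ over $C$. Set $\phi(z_j)=z_j^p$, and let $D_0$ be the $\delta$-algebra over $A[z]$ with generators $y_1,\dots,y_r$ and relations $h_j=dy_j$. Let $D$ be the colimit of $D_0$ along $\phi$.

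The ring $\widehat D/d\widehat D$ is a perfectoid $C$-algebra, so it is a $C'$-algebra by Lemma~\ref{lemma:homeo}. Hence each $a_i$ lies in $(d,p^N)D$. It follows that for some $e$,
\begin{equation}
\label{equation:divisible}
\phi^e(h_j)=0\quad\text{and}\quad p^N\text{ divides }\phi^e(a_i)\qquad\text{for all }i,j
\end{equation}
in the ring $D_0/\phi^e(d)D_0$. Identify $R_e$ with $A/(\phi^e(d))$. Then this ring is generated over $R_e[z]$ by the components $y_{j,s}$ of Witt vectors $y_j$, subject to the components of $h_j=dy_j$. For some~$\ell$, the relations of index at most $\ell$ already imply~\eqref{equation:divisible}. Let $B'$ be the ring obtained by imposing only those relations, and setting $y_{j,s}=0$ for $s\ge\ell$. It is defined over $R_e$ by $r(\ell+1)$ equations in the $r(\ell+1)$ unknowns $z_j,\,y_{j,0},\dots,y_{j,\ell-1}$.

The map of $\delta$-rings $A\to W(k)$ sends each $x_i$ to the Teichm\"uller representative of $0$, and so sends $d$ to $p$. In characteristic $p$ one has $py_j=(0,y_{j,0}^p,y_{j,1}^p,\dots)$. The closed fiber of $B'$ is therefore obtained from $k[z]/(h)=C/\frakm C$ by adjoining $p$-th roots of $r\ell$ elements, and is nonzero and Artinian. By Lemma~\ref{lemma:factor}, the ring $B'$ maps to a finite complete intersection $B$ over $R_e$. By~\eqref{equation:divisible}, the endomorphism $\phi^e$ of $A[z]$ induces an $R$-algebra homomorphism $C\to B$ that takes each $a_i$ into $p^NB$. Since $B$ is $p$-torsion-free, this extends to $C'$.
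\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deformations of abelian covers}
\label{section:exact}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The algebra $B$ in Proposition~\ref{proposition:approximate} depends on $N$, so one cannot pass to a limit. Instead, we correct a single approximate homomorphism by Newton's method, in the following form due to Elkik \cite{Elkik}. We include the proof, since it matters that the constant is independent of~$B$.

\begin{lemma}
\label{lemma:newton}
Let $C_0$ be a finitely generated $R$-algebra such that $C_0[1/p]$ is smooth over $R[1/p]$. Then there is an integer $N\ge1$ such that, for each $p$-torsion-free and $p$-adically complete $R$-algebra $B$, each $R$-algebra map $C_0\to B/p^NB$ agrees modulo $p$ with an $R$-algebra map $C_0\to B$.
\end{lemma}

\begin{proof}
Write $C_0=R[y]/J$, where $J=(g_1,\dots,g_s)$. By smoothness, there is a tuple $\epsilon$ of elements of $J[1/p]$ with $g_j(y+\epsilon)\in J^2[1/p]$. Choose $c\ge0$ such that $p^c\epsilon$ has entries in $J$, and $p^cg_j(y+\epsilon)\in J^2$ for all $j$. If a tuple $b$ in $B$ has $J(b)\subseteq p^nB$ with $n>c$, then $b'\colonequals b+\epsilon(b)$ is congruent to $b$ modulo $p^{n-c}$, and $J(b')\subseteq p^{2n-c}B$. Iterating, we see that $N=c+1$ works.
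\end{proof}

The lemma does not apply to $S$, which may be ramified over $R[1/p]$ along a singular divisor. We therefore place a cover of $S[1/p]$ in a family with smooth total space. The construction moves the branch divisors in Pardini's building data \cite{Pardini}, and uses a variant of Kawamata's covering trick \cite{Kawamata}.

Set $U\colonequals\Spec R[1/p]$. Fix a power $q$ of $p$ and a primitive $q$-th root of unity $\zeta\in R^+$. The ring $O\colonequals R[1/p][\zeta]$ is a regular domain, and $Z\colonequals\Spec O$ is a finite \'etale Galois cover of $U$, say with group $\Delta$. By a \emph{twisted group} we mean a finite \'etale commutative group scheme over $U$ that is killed by $q$, and becomes constant over $Z$.

\begin{lemma}
\label{lemma:smoothing}
Let $\calG$ be a twisted group, and let $Y$ be the normalization of $U$ in a $\calG$-torsor over $\ffrac(R)$. Then there exist a polynomial $\theta\in R[1/p][t_1,\dots,t_m]$ with constant term $1$, a finite flat morphism
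\[
\pi\colon\calM\to\Spec R[1/p][t_1,\dots,t_m,1/\theta],
\]
a homomorphism of twisted groups $\calH\to\calG$, and an action of $\calH$ on $\calM$ preserving $\pi$, such that:
\begin{enumerate}[\quad\rm(1)]
\item $\calM$ is smooth over $U$;
\item each geometric fiber of $\pi$ is, as a set, a single orbit;
\item the closed subscheme $t=0$ of $\calM$ has an $\calH$-equivariant $U$-morphism to $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $Z$, and descend at the end. The coordinate ring of the normal scheme $Y\times_UZ$ is the direct sum of its eigenspaces $\calL_\chi$, indexed by the characters of $\calG(O)$. These are reflexive $O$-modules of rank one, hence invertible. We may therefore write
\[
\calL_\chi\calL_{\chi'}\ =\ \Big(\prod_{\frakp\in\calP}\frakp^{\epsilon_\frakp(\chi,\chi')}\Big)\calL_{\chi\chi'},
\]
where $\calP$ is a finite $\Delta$-stable set of height one primes of $O$. By commutativity and associativity, each $\epsilon_\frakp$ is a symmetric normalized $2$-cocycle, with nonnegative integer values.

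Choose a finite generating set $I_\frakp$ for each $\frakp\in\calP$, with $\tau(I_\frakp)=I_{\tau\frakp}$ for $\tau\in\Delta$. Let $\calV$ be the total space of the vector bundle on $Z$ whose module of sections is
\[
\bigoplus_{\frakp\in\calP}\Big(\frakp^{-1}\oplus\bigoplus_{i\in I_\frakp}\frakp\Big).
\]
On $\calV$ there are tautological sections $s_\frakp$ of the pullback of $\frakp^{-1}$, and $a_{\frakp,i}$ of the pullback of~$\frakp$. Let $\sigma\colon Z\to\calV$ be the section given by $s_\frakp=1$ and $a_{\frakp,i}=i$. Its image lies in the open set $\calV^\circ$ where, for each $\frakp$, at least one of the sections $a_{\frakp,i}$ does not vanish.

Define a multiplication on $\bigoplus_\chi\calL_\chi\otimes_O\calO(\calV)$ by
\[
u*v\ \colonequals\ uv\prod_{\frakp\in\calP}s_\frakp^{\epsilon_\frakp(\chi,\chi')}\qquad\text{for }u\in\calL_\chi\text{ and }v\in\calL_{\chi'}.
\]
The cocycle identities show that this is a commutative algebra. Its spectrum $\calY$ is finite over $\calV$, carries an action of $\calG(O)$, and satisfies $\sigma^*\calY=Y\times_UZ$. Where no $s_\frakp$ vanishes, the multiplication maps between eigenspaces are isomorphisms, so $\calY$ is a torsor there.

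Let $\calW$ be the normalization of $\calV^\circ$ in the field obtained by adjoining a $q$-th root of each of the functions $s_\frakp a_{\frakp,i}$. Locally on $Z$, we may trivialize the ideals $\frakp$, so that $\calV$ is an affine space with coordinates $s_\frakp$ and $a_{\frakp,i}$. On the open set where chosen coordinates $a_{\frakp,i(\frakp)}$ are invertible, one for each $\frakp$, another system of coordinates is
\[
a_{\frakp,i(\frakp)},\qquad s_\frakp a_{\frakp,i(\frakp)},\qquad a_{\frakp,i}/a_{\frakp,i(\frakp)}\quad\text{for }i\ne i(\frakp),
\]
and $\calW$ is obtained by extracting $q$-th roots of the coordinates of the second and third kinds. Hence $\calW$ is smooth over $Z$. It is finite and flat over $\calV^\circ$, generically Galois with group $\prod_\frakp\mu_q^{I_\frakp}$, and has ramification index $q$ along each divisor $s_\frakp=0$.

Let $\calM$ be the normalization of $\calW$ in the generic fiber of $\calY\times_\calV\calW$. We are in characteristic zero, so the inertia groups of $\calY$ in codimension one are cyclic, of order dividing $q$. By Abhyankar's lemma, $\calM\to\calW$ is \'etale in codimension one. Since $\calW$ is regular, it is \'etale by purity of the branch locus. Thus $\calM$ is smooth over $Z$, and finite and flat over $\calV^\circ$. The group $\calH\colonequals\calG(O)\times\prod_\frakp\mu_q^{I_\frakp}$ acts on $\calM$ with quotient $\calV^\circ$, and hence transitively on geometric fibers. The equivariant map $\calM\to\calY$ restricts to a map $\sigma^*\calM\to Y\times_UZ$.

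The group $\Delta$ permutes the modules $\calL_\chi$, the primes $\frakp$, the sections $s_\frakp$ and $a_{\frakp,i}$, and the adjoined roots. It thereby acts compatibly on $\calV$, $\calY$, $\calW$, $\calM$, and $\calH$, commuting with $\sigma$. So all of these descend to $U$. Finally, take the product of $\calV$ and of $\calM$ with a complementary vector bundle, and translate by $\sigma$. Then $\calV$ becomes $\Spec R[1/p][t_1,\dots,t_m]$, and $\sigma$ becomes the section $t=0$. The ideal of the complement of $\calV^\circ$ is comaximal with $(t)$, so it contains a polynomial $\theta$ with constant term $1$. Invert $\theta$.
\end{proof}

\begin{proposition}
\label{proposition:exact}
Let $\calG$ and $Y$ be as in Lemma~\ref{lemma:smoothing}. Let $\Xi\subseteq\calO(Y)$ be a finite set of elements that are integral over $R$. Assume that each element of $\calG(O)$ takes each element of $\Xi$ to a power of $\zeta$ times an element of $\Xi$. Then there exist a finite complete intersection $B$ over $R$, and an $R$-algebra homomorphism $\psi\colon\calO(Y)\to B[1/p]$ with $\psi(\Xi)\subseteq B$.
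\end{proposition}

\begin{proof}
Take $\calM=\Spec\calC$ as in Lemma~\ref{lemma:smoothing}, and let $\iota\colon\calO(Y)\to\calC/(t)$ be the map from part~(3). Set $\Lambda\colonequals R[1/p][t,1/\theta]$ and $\calC_O\colonequals\calC\otimes_{R[1/p]}O$. The group $H\colonequals\calH(O)$ acts on $\calC_O$.

\emph{Step 1: an integral model.} Let $R'\colonequals R[[w_1,\dots,w_m]]$. For a large integer $c$, the substitution $t_i=p^cw_i$ takes $\theta$ to a unit of $R'$, and so defines a map $\Lambda\to R'[1/p]$. We note the following:
\begin{itemize}
\item[$(*)$] If $y\in\calC_O$ is integral over $R$ modulo $(t)$, then for all large $c$ its image in $\calC_O\otimes_\Lambda R'[1/p]$ is integral over $R'$.
\end{itemize}
Indeed, $\calC_O$ is finite and locally free over $\Lambda$. Since $R$ is normal, the coefficients of the characteristic polynomial of $y$ lie in $R+(t)\Lambda$, so they map into $R'$ when $c$ is large.

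For $\xi\in\Xi$, choose a lift $y_\xi\in\calC$ of $\iota(\xi)$. Choose generators $y_1,\dots,y_s$ for the $R[1/p]$-algebra $\calC$, scaled by powers of $p$ so that each $y_j/p$ is integral over $R$ modulo $(t)$. For $h\in H$ and $\xi\in\Xi$, the hypothesis gives $h(\xi)=\eta\xi'$, with $\eta$ a power of $\zeta$ and $\xi'\in\Xi$. Since $\iota$ is equivariant, $h(y_\xi)-\eta y_{\xi'}$ is zero modulo $(t)$. By $(*)$, we may fix $c$ such that the finitely many elements
\begin{equation}
\label{equation:integral}
y_\xi,\qquad y_j/p,\qquad\big(h(y_\xi)-\eta y_{\xi'}\big)/p
\end{equation}
become integral over $R'$. Let $C$ be the $R'$-subalgebra of $\calC\otimes_\Lambda R'[1/p]$ generated by the $y_\xi$ and the $y_j$. It is module-finite over $R'$, and $C[1/p]=\calC\otimes_\Lambda R'[1/p]$.

\emph{Step 2: the $R'$-algebra $C$ is of $p$-abelian type.} Let $E$ be a finite Galois extension of $\ffrac(R')$ that contains $O$ and the residue fields of $C\otimes_{R'}\ffrac(R')$. Let $T$ be the integral closure of $R'$ in $E$. The set $\Omega$ of $R'$-algebra maps $C\to T$ is the set of points in a geometric fiber of $\pi$, all of which are $E$-rational. The group $H=\calH(E)$ acts transitively on $\Omega$, and condition~(i) of Definition~\ref{definition:type} holds because the action is defined over $U$. Explicitly, each $\omega\in\Omega$ induces an $O$-algebra map $\calC_O\to T[1/p]$, and $h+\omega=\omega\circ h$.

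This description gives condition~(ii) for the primes $\frakq$ that do not contain $p$. By~\eqref{equation:integral}, each $\omega\in\Omega$ satisfies
\[
\omega(y_j)\equiv0\qquad\text{and}\qquad(h+\omega)(y_\xi)\equiv\eta\,\omega(y_{\xi'})\qquad\text{modulo }pT.
\]
Since the $y_j$ and $y_\xi$ generate $C$, this gives (ii) for the primes that contain $p$.

\emph{Step 3: correction.} Let $C_0$ be the $R$-subalgebra of $\calC$ generated by the $y_\xi$, the $y_j$, and the elements $t_i/p^c$. Then $C_0[1/p]=\calC$ is smooth over $R[1/p]$; let $N$ be as in Lemma~\ref{lemma:newton}. Proposition~\ref{proposition:approximate}, applied over $R'$, gives a finite complete intersection $B'$ over $R'$, and an $R'$-algebra map $C\to B'/p^NB'$. Its composite with $C_0\to C$ sends $t_i/p^c$ to $w_i$. By Lemma~\ref{lemma:newton}, there is an $R$-algebra map $\alpha\colon C_0\to B'$ such that
\[
w_i'\ \colonequals\ \alpha(t_i/p^c)\ \equiv\ w_i\quad\text{modulo }pB'.
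\]

Set $B\colonequals B'/(w_1',\dots,w_m')$. Since $p\in\frakm$, we have $(\frakm,w')B'=(\frakm,w)B'$. Thus $B/\frakm B$ is nonzero and finite over $k$, and $B$ is module-finite over the complete ring $R$. Moreover, the $w_i'$ and a system of parameters for $R$ together form a system of parameters at each maximal ideal of the complete intersection $B'$. Hence $B$ is a finite complete intersection over $R$. The map $\alpha$ induces $\calC/(t)\to B[1/p]$, and we let $\psi$ be its composite with $\iota$. Then $\psi(\xi)$ is the image of $\alpha(y_\xi)$, and so lies in $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main} in case \textup{(b)} of Lemma~\ref{lemma:reduction}]
Let $\nu$ be the order of $G_2$. After a finite \'etale extension of $R$, which replaces $G$ by a subgroup, we may assume that $R$ contains a primitive $\nu$-th root of unity. Let $f_1,\dots,f_r$ be the elements that Lemma~\ref{lemma:tame} provides for $S_2$. Choose a power $q$ of $p$ that kills $G_1$, and let $Y$ be the normalization of $U$ in
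\[
L_1[g_1,\dots,g_r]/(g_1^q-f_1,\ \dots,\ g_r^q-f_r),
\]
which is a torsor under the twisted group $G_1\times\mu_q^r$. Let $\Xi$ consist of $g_1,\dots,g_r$, and a finite $G_1$-stable set of generators for the $R$-algebra $S_1$. Proposition~\ref{proposition:exact} gives a finite complete intersection $B$, and a map $\psi\colon\calO(Y)\to B[1/p]$ that takes $S_1$ and each $g_j$ into $B$.

We claim that the ring
\[
\calE\ \colonequals\ \calO(Y)[v_1,\dots,v_r]/(v_1^\nu-g_1,\ \dots,\ v_r^\nu-g_r)
\]
is normal. It is free over $\calO(Y)$, so it satisfies $(S_2)$. A height one prime of $\calO(Y)$ contains at most one of the $g_j$. If it contains $g_j$, then $g_j$ is a uniformizer there, since the ramification index over $U$ divides $q$, while $g_j^q=f_j$ is a prime element of $R$. Thus $\calE$ is regular in codimension one, proving the claim.

The ring $S_1$ maps to $\calE$. So does $S_2$, by Lemma~\ref{lemma:tame} and the substitution $z_j=v_j^q$. Since $L$ is the tensor product of $L_1$ and $L_2$ over $\ffrac(R)$, and $\calE$ is normal, these maps extend to $S\to\calE$. Now set
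\[
C\ \colonequals\ B[v_1,\dots,v_r]/\big(v_1^\nu-\psi(g_1),\ \dots,\ v_r^\nu-\psi(g_r)\big),
\]
a finite complete intersection over $R$. The composite $S\to\calE\to C[1/p]$ takes $S_1$ and $S_2$ into $C$. Let $C'$ be the subring of $C[1/p]$ generated by $C$ and the image of $S$. The extension $C\subseteq C'$ is module-finite, so each homomorphism from $C$ to an algebraically closed field extends to $C'$, and the extension is unique by Lemma~\ref{lemma:primary}. By Proposition~\ref{proposition:frobenius}, the ring $C'$ maps to a finite complete intersection over $R$, and hence so does $S$.
\end{proof}

\begin{remark}
The theorem also covers the radical extensions considered in \cite{Katz, Sridhar1, Sridhar2} when $R$ is Henselian, with any number of roots of any order. Let $R$ be a Henselian unramified regular local ring of mixed characteristic, and let $L$ be obtained from $\ffrac(R)$ by adjoining $n$-th roots of finitely many elements. For $\zeta_n$ a primitive $n$-th root of unity, $R[\zeta_n]$ is regular by \cite[\S3]{Katz:Sridhar}, and it is local and Henselian. The field $L(\zeta_n)$ is abelian over its fraction field. Hence the integral closure of $R$ in $L$ has a small Cohen-Macaulay algebra.
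\end{remark}

\begin{remark}
Theorem~\ref{theorem:main} fails for the dihedral group of order $8$ in each positive characteristic. Let $E$ be an elliptic curve over an algebraically closed field $k$ of characteristic $p$. The composite
\[
E\times E\to\PP^1\times\PP^1\to\Sym^2\PP^1\ =\ \PP^2
\]
is Galois with this group. Let $S$ be the completed section ring of the pullback of $\calO_{\PP^2}(1)$. Then $S$ is the integral closure of $k[[x,y,z]]$ in a dihedral extension of degree $8$. Being a completed cone over an abelian surface, it has no small Cohen-Macaulay algebra by \cite{Bhatt:small}. Thus ``abelian'' cannot be replaced by ``nilpotent,'' and taking $p=2$ shows that it is not enough for the Galois group to be a $p$-group.
\end{remark}

For an arbitrary regular local ring of mixed characteristic, Theorem~\ref{theorem:main} applies to the Henselization, so its conclusion holds after a local \'etale extension of $R$. We do not know whether that extension is needed:

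\begin{question}
Let $R$ be a regular local ring of mixed characteristic that is not Henselian. Does the integral closure of $R$ in a finite abelian extension of $\ffrac(R)$ have a small Cohen-Macaulay algebra?
\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{MSS}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\bibitem[An]{Anghel}
C.~Anghel, \emph{Polarized varieties without arithmetically Cohen-Macaulay bundles and section rings without graded maximal Cohen-Macaulay modules in characteristic zero}, arXiv:2609.15589.

\bibitem[Ar]{Artin}
M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Inst. Hautes \'Etudes Sci. Publ. Math.~\textbf{36} (1969), 23--58.

\bibitem[Bh1]{Bhatt:small}
B.~Bhatt, \emph{On the non-existence of small Cohen-Macaulay algebras}, J. Algebra~\textbf{411} (2014), 1--11.

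\bibitem[Bh2]{Bhatt:plus}
B.~Bhatt, \emph{Cohen-Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BS]{BS}
B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math.~(2)~\textbf{196} (2022), 1135--1275.

\bibitem[Bo]{Bourbaki}
N.~Bourbaki, \emph{Commutative algebra, Chapters 1--7}, Springer-Verlag, Berlin, 1989.

\bibitem[\v CS]{CS}
K.~\v Cesnavi\v cius and P.~Scholze, \emph{Purity for flat cohomology}, Ann. of Math.~(2)~\textbf{199} (2024), 51--180.

\bibitem[Ch]{Chen}
L.~Chen, \emph{A local cohomology obstruction to small Cohen-Macaulay modules}, arXiv:2609.24142.

\bibitem[El]{Elkik}
R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup.~(4)~\textbf{6} (1973), 553--603.

\bibitem[Ho]{Hochster}
M.~Hochster, \emph{Cohen-Macaulay modules}, in: Conference on Commutative Algebra, Lecture Notes in Math.~\textbf{311}, Springer, Berlin, 1973, 120--152.

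\bibitem[HH]{HH}
M.~Hochster and C.~Huneke, \emph{Infinite integral extensions and big Cohen-Macaulay algebras}, Ann. of Math.~(2)~\textbf{135} (1992), 53--89.

\bibitem[Kat]{Katz}
D.~Katz, \emph{On the existence of maximal Cohen-Macaulay modules over $p$th root extensions}, Proc. Amer. Math. Soc.~\textbf{127} (1999), 2601--2609.

\bibitem[KS]{Katz:Sridhar}
D.~Katz and P.~Sridhar, \emph{On abelian extensions in mixed characteristic and ramification in codimension one}, arXiv:2403.04972.

\bibitem[Kaw]{Kawamata}
Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math.~\textbf{43} (1981), 253--276.

\bibitem[Ko]{Koh}
J.~Koh, \emph{Degree $p$ extensions of an unramified regular local ring of mixed characteristic $p$}, J. Algebra~\textbf{99} (1986), 310--323.

\bibitem[MSS]{MSS}
A.~Maithani, A.~K.~Singh, and P.~Sridhar, \emph{Abelian extensions of equicharacteristic regular rings need not be Cohen-Macaulay}, arXiv:2511.19800.

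\bibitem[Op]{OpenAI}
OpenAI, \emph{A complete local domain without a small Cohen-Macaulay module}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[Pa]{Pardini}
R.~Pardini, \emph{Abelian covers of algebraic varieties}, J. Reine Angew. Math.~\textbf{417} (1991), 191--213.

\bibitem[Po1]{Popescu:Neron}
D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J.~\textbf{104} (1986), 85--115.

\bibitem[Po2]{Popescu:Swan}
D.~Popescu, \emph{On a question of Swan}, with an appendix by K.~\v Cesnavi\v cius, Algebr. Geom.~\textbf{6} (2019), 716--729.

\bibitem[Ro]{Roberts}
P.~Roberts, \emph{Abelian extensions of regular local rings}, Proc. Amer. Math. Soc.~\textbf{78} (1980), 307--310.

\bibitem[ST]{ST}
K.~Shimomoto and E.~Tavanfar, \emph{On local rings without small Cohen-Macaulay algebras in mixed characteristic}, arXiv:2109.12700.

\bibitem[Sr1]{Sridhar1}
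P.~Sridhar, \emph{Existence of birational small Cohen-Macaulay modules over biquadratic extensions in mixed characteristic}, J. Algebra~\textbf{582} (2021), 100--116.

\bibitem[Sr2]{Sridhar2}
P.~Sridhar, \emph{On the existence of birational maximal Cohen-Macaulay modules over biradical extensions in mixed characteristic}, J. Pure Appl. Algebra~\textbf{225} (2021).

\bibitem[SP]{Stacks}
The Stacks Project Authors, \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
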